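\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\Var}{Var}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Slow quantum annealing for the Edwards--Anderson\\ spin glass in a weak transverse field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Edwards--Anderson spin glass with Gaussian couplings in a transverse field, on a cube or a torus of side $N$ in any dimension $d\ge2$. Avoided level crossings inside the glass phase have long been expected to defeat the quantum adiabatic algorithm. We prove that they occur. With probability tending to one, the spectral gap among even states falls below $\exp(-N^c)$ at some field smaller than $N^{-c}$, and every schedule that obeys the adiabatic condition lasts at least $\exp(N^c)$. The proof surrounds the classical ground state with a bottleneck and shows that a weak field drives the quantum ground state across it.
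\end{abstract}

\tableofcontents

\section{Introduction and definitions}

\subsection{Introduction}

Quantum annealing \cite{KN,FGGS} looks for the minimum of a classical energy by slowly removing a transverse field. Its adiabatic running time is governed by the smallest spectral gap met on the way. The Edwards--Anderson model has served as a test case since \cite{SMTC}, where the slow convergence of the method was attributed to a cascade of Landau--Zener crossings.

Perturbation theory suggests that distant configurations cross at a weak field, with very small gaps \cite{AC,AKR,LMSS}. The relevance of this mechanism to typical instances was disputed in \cite{KS}. Knysh \cite{Kn} later found stretched exponential gaps inside the glass phase of a mean-field model, and connected them with chaos in the transverse field. Rigorous results are available for specially designed instances \cite{DMV} and for unstructured random energies \cite{FGGGS,AW}.

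For the Edwards--Anderson model itself the evidence is numerical, and recent work concentrates on the quantum critical point \cite{BGMP,BAGP}. Bernaschi, Gonz\'alez-Adalid Pemart\'in, Mart\'in-Mayor and Parisi \cite{BGMP} stress that only the gap among states that are even under the global spin flip matters for annealing. In two dimensions, with $\pm1$ couplings, they find that this gap closes algebraically at criticality. They leave open what happens between the critical point and zero field.

We answer this question for Gaussian couplings, in every dimension $d\ge2$. The minimal even gap of a typical instance is at most stretched exponential (Theorem~\ref{thm:main}). We know of no earlier proof of a superpolynomial bound for this model. The result includes the planar case, where a classical algorithm finds the ground state in polynomial time \cite{Ba}.

We do not assume spin glass order or many-body localization. The closest rigorous work on the classical model is that of Chatterjee \cite{Ch}, who deduced from gauge symmetry that the ground state is chaotic in the couplings and has large critical droplets. We use the same symmetry in Lemma~\ref{lem:critical}. The main difficulty is to obtain chaos in the transverse field, which brings no new randomness, and to obtain it with probability tending to one.

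The rest of this section defines the model and fixes the scales. The results are stated in Section~\ref{sec:results} and proved in Section~\ref{sec:proofs}.

\subsection{The Edwards--Anderson model}

Let $d\ge2$. Let $\Lambda$ be either the cube $\{1,\dots,N\}^d$ or the torus $(\mathbb Z/N\mathbb Z)^d$, with $n=N^d$ sites and with set of nearest-neighbor bonds $E$. We write $B(z,r)$ for the set of sites at $\ell^\infty$-distance at most $r$ from $z$. A bond is \emph{inside} $U\subset\Lambda$ if both its endpoints are in $U$, and it \emph{touches} $U$ if at least one is. The \emph{cut} $\partial S$ consists of the bonds with exactly one endpoint in $S$.

The couplings $J=(J_e)_{e\in E}$ are independent standard Gaussian variables. For $\sigma\in\{\pm1\}^\Lambda$ and $e=\{x,y\}$ we put $\sigma_e=\sigma_x\sigma_y$ and
\[
\cH_J(\sigma)=-\sum_{e\in E}J_e\sigma_e,\qquad W(S;\sigma,J)=\sum_{e\in\partial S}J_e\sigma_e .
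\]
If $\sigma^S$ is obtained by flipping the spins of $S$, then $\cH_J(\sigma^S)-\cH_J(\sigma)=2W(S;\sigma,J)$. We abbreviate $\sigma^{\{x\}}$ to $\sigma^x$.

Almost surely, no nontrivial integer combination of the couplings vanishes. In particular $\cH_J$ has a unique pair of minimizers $\pm\sigma^*$. Two elementary properties will be used throughout.
\begin{description}
\item[Gauge symmetry.] For $\tau\in\{\pm1\}^\Lambda$, the map $J_e\mapsto\tau_eJ_e$ preserves the law of $J$ and changes $\sigma^*$ into $\tau\sigma^*$.
\item[Monotonicity.] The couplings for which a given $\sigma$ minimizes $\cH_J$ form a convex cone. This cone is stable under increasing any $J_e\sigma_e$.
\end{description}

\subsection{The transverse field}

For $\Gamma\ge0$ the quantum Hamiltonian acts on $\ell^2(\{\pm1\}^\Lambda)$ by
\[
(H_{J,\Gamma}\psi)(\sigma)=\cH_J(\sigma)\psi(\sigma)-\Gamma\sum_{x\in\Lambda}\psi(\sigma^x).
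\]
It preserves the \emph{even} functions, those with $\psi(-\sigma)=\psi(\sigma)$. We call $\gap(J,\Gamma)$ the difference between its two lowest eigenvalues on that subspace.

For $\Gamma>0$, the Perron--Frobenius theorem shows that the lowest eigenvalue $\cE(J,\Gamma)$ is simple, with a positive, even, normalized eigenvector $\psi_{J,\Gamma}$. We write $\mu_{J,\Gamma}=\psi_{J,\Gamma}^2$ both for the resulting probability measure and for its expectation. Subscripts are dropped when they are clear. The variational principle gives
\begin{equation}\label{eq:var}
\cE(J',\Gamma)\le\cE(J,\Gamma)-\sum_{e\in E}(J'_e-J_e)\,\mu_{J,\Gamma}(\sigma_e).
\end{equation}

A schedule $t\mapsto\Gamma(t)$ obeys the \emph{adiabatic condition} if
\[
|\dot\Gamma|\,\bigl\|(H-\cE)^{-1}\partial_\Gamma\psi\bigr\|\le1\quad\text{at all times},
\]
the inverse being taken on the orthogonal complement of $\psi$. In terms of the excited states $\psi_k$ and their energies $\cE_k$, this is the usual requirement $\sum_k|\langle\psi_k,\dot H\psi\rangle|^2/(\cE_k-\cE)^4\le1$. Such a schedule needs a time at least
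\[
\mathcal T(J,\Gamma_1)=\int_0^{\Gamma_1}\bigl\|(H-\cE)^{-1}\partial_\Gamma\psi\bigr\|\,d\Gamma
\]
to bring the field from $\Gamma_1$ to $0$.

\subsection{Scales}

We fix the following parameters, with no attempt at optimization:
\begin{gather*}
\kappa=10^6d^2,\qquad a_0=\frac{d}{5(d+2)(\kappa+90)},\qquad \ell=\lfloor N^{a_0}\rfloor,\qquad L=\ell^{d+2},\\
\Delta=L^{-2},\quad \varepsilon=L^{-6},\quad \gamma=L^{-7},\quad \delta=L^{-8},\quad \Gamma_0=L^{-11},\quad \eta=L^{-\kappa-90},\\
K=4\sqrt{\log L},\qquad M=\lfloor 3^{-d-1}\ell\rfloor .
\end{gather*}
We always assume that $N$ is large. Then $\eta^{-5}\le n\le\eta^{-6}$. The constants $c,C>0$ depend only on $d$ and may change from line to line, and we use $C\ell^{d+1}\le L$ without comment. ``With high probability'' (w.h.p.) means with probability tending to one as $N\to\infty$.

\section{Main Results}\label{sec:results}

\subsection{Slow annealing}

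\begin{theorem}\label{thm:main}
For every $d\ge2$ there is $c>0$ such that, with high probability,
\[
\inf_{0<\Gamma\le N^{-c}}\gap(J,\Gamma)\le\exp(-N^c)
\qquad\text{and}\qquad
\mathcal T(J,N^{-c})\ge\exp(N^c).
\]
\end{theorem}

The second inequality shows that the small gap is not made harmless by a small matrix element. It applies to schedules that depend on the instance.

\begin{remark}
The proof gives $c=a_0/2$, which is surely far from optimal. The theorem concerns the spectrum and adiabatic schedules. It does not bound the running time of protocols that leave the ground state. The proof also uses the Gaussian law, and does not cover $\pm1$ couplings.
\end{remark}

\subsection{The bottleneck and the escape}

Theorem~\ref{thm:main} follows from two statements about the configurations close to $\sigma^*$. Let $D_z(\sigma)$ be the number of bonds $e$ inside $B(z,\ell)$ such that $\sigma_e\ne\sigma^*_e$, and let
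\[
\cG_0=\{\sigma:\ D_z(\sigma)\le2M\text{ for all }z\in\Lambda\}.
\]
For a set $\cG$ of configurations, $\partial\cG$ denotes the set of those $\sigma$ for which, for some $x$, exactly one of $\sigma$ and $\sigma^x$ belongs to $\cG$.

\begin{theorem}\label{thm:bottle}
There is $c>0$ such that, with high probability, there exists a set $\cG=-\cG$ with $\sigma^*\in\cG\subset\cG_0$ and
\[
\mu_{J,\Gamma}(\partial\cG)\le e^{-c\ell}\qquad\text{for all }\Gamma\in(0,\Gamma_0].
\]
\end{theorem}

\begin{theorem}\label{thm:escape}
With high probability, $\mu_{J,\Gamma_0}(\cG_0)<1-1/n$.
\end{theorem}

\section{Proofs}\label{sec:proofs}

\subsection{Heuristics and organization of the proofs}

Section~\ref{sec:bottle} proves Theorem~\ref{thm:bottle}. In a box of side $\ell$, only a bounded number of excitations of $\sigma^*$ cost less than $\Delta$. Hence some long interval of values of $D_z$ is reached by none of them. The field is much weaker than $\Delta$, so the wave function decays exponentially inside that interval.

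For Theorem~\ref{thm:escape} we compare two instances $J^1$ and $J^2$ whose couplings differ by a noise of size $\eta\ll\Gamma_0^4$. Section~\ref{sec:droplets} is purely classical. It shows that the two ground states differ by large droplets, along $n\eta$ bonds up to a fixed power of $L$. It also shows that many of these bonds lie next to a very strong bond, which we use as a probe.

The strength of a very strong bond has no effect on the classical ground state. It does affect the quantum energy at order $\Gamma_0^2$, in a way that depends on the neighboring spins. Suppose that both quantum ground states stayed close to the classical ones. Then the probes would make the difference of their energies fluctuate by about $\Gamma_0^2\sqrt{n\eta}$. But Gaussian concentration bounds this difference by about $\eta\sqrt n$, which is much smaller. This argument is carried out in Section~\ref{sec:escape}, and Theorem~\ref{thm:main} is deduced in Section~\ref{sec:final}.

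We use two classical inequalities.
\begin{description}
\item[Brascamp--Lieb \cite{BL}.] If $X$ is a standard Gaussian vector conditioned on a convex set of positive measure, then $\Var F(X)\le\EE|\nabla F(X)|^2$ for every locally Lipschitz $F$.
\item[Erd\H os \cite{Er}.] A subset of $\{0,1\}^m$ that contains no chain of $k+1$ elements has at most $k\binom{m}{\lfloor m/2\rfloor}$ elements.
\end{description}

\subsection{The bottleneck}\label{sec:bottle}

The first lemma is a version of the isolation lemma of \cite{MVV}. For $F\subset E$ and $t>0$, let
\[
\mathcal N(F,t)=\{(\sigma_e)_{e\in F}:\ \cH_J(\sigma)\le\cH_J(\sigma^*)+2t\}.
\]

\begin{lemma}\label{lem:isol}
For every $k\ge1$ there is $C_k$ such that
\[
\PP\bigl(|\mathcal N(F,t)|>2^{k-1}\bigr)\le C_k(|F|t)^k .
\]
\end{lemma}

\begin{proof}
An affine space of dimension $k-1$ contains at most $2^{k-1}$ points of $\{\pm1\}^F$. On the event considered, there is therefore a set $F'\subset F$ of $k$ bonds, and there are $k+1$ elements of $\mathcal N(F,t)$, whose restrictions $\omega_0,\dots,\omega_k$ to $F'$ are affinely independent.

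Fix $F'$, the $\omega_i$ and the couplings outside $F'$. Let $V(\omega)$ be the least energy of the bonds outside $F'$ among configurations that equal $\omega$ on $F'$. Then
\[
|J_{F'}\cdot(\omega_i-\omega_0)-V(\omega_i)+V(\omega_0)|\le2t,\qquad i=1,\dots,k.
\]
The vectors $\omega_i-\omega_0$ form an invertible integer matrix, so $J_{F'}$ lies in a set of volume at most $(4t)^k$. A union bound over $F'$ and the $\omega_i$ ends the proof.
\end{proof}

Next we localize the eigenvalue equation. Let $U\subset\Lambda$ and $\zeta\in\{\pm1\}^U$. Write $\psi_\zeta=\psi(\zeta,\cdot)$, a function of the spins outside $U$, so that $\|\psi_\zeta\|^2=\mu(\sigma|_U=\zeta)$. Let $H_\zeta$ be the compression of $H$ to the configurations that equal $\zeta$ on $U$. Then
\begin{equation}\label{eq:local}
(H_\zeta-\cE)\psi_\zeta=\Gamma\sum_{y\in U}\psi_{\zeta^y},\qquad H_\zeta\ge\cE .
\end{equation}
If $S\subset U$ and all the bonds of $\partial S$ are inside $U$, then also
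\begin{equation}\label{eq:shift}
H_{\zeta^S}=H_\zeta+2W(S;\zeta,J).
\end{equation}
We say that $\zeta$ is \emph{$t$-improvable} if $W(S;\zeta,J)\le-t$ for some such $S$. In that case $H_\zeta-\cE\ge2t$, and therefore
\begin{equation}\label{eq:sub}
\|\psi_\zeta\|\le\frac{\Gamma}{2t}\sum_{y\in U}\|\psi_{\zeta^y}\| .
\end{equation}
Iterating this inequality gives a decay estimate of a familiar kind; see \cite{YNL} for related many-body bounds.

\begin{lemma}\label{lem:decay}
Let $\cI\subset\{\pm1\}^U$ and $r\ge1$. If every configuration at Hamming distance less than $r$ from $\cI$ is $t$-improvable, then $\mu(\sigma|_U\in\cI)\le(\Gamma|U|/t)^{2r}$.
\end{lemma}

\begin{proof}
Let $p_j$ be the probability that $\sigma|_U$ is at distance at most $j$ from $\cI$. For $j<r$, square \eqref{eq:sub}, apply the Cauchy--Schwarz inequality and sum over $\zeta$. This gives $p_j\le(\Gamma|U|/t)^2p_{j+1}$. Finally $p_r\le1$.
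\end{proof}

A configuration with few defects can be repaired locally.

\begin{lemma}\label{lem:repair}
Let $U=B(z,3\ell)$ and $\zeta\in\{\pm1\}^U$. Assume that $\zeta_e\ne\sigma^*_e$ for at most $2\ell$ bonds inside $U$. Then there is $S\subset U$, with $\partial S$ inside $U$, such that
\[
W(S;\zeta,J)=-W(S;\sigma^*,J)
\]
and such that exactly $D_z(\zeta)$ bonds of $\partial S$ are inside $B(z,\ell)$.
\end{lemma}

\begin{proof}
The spheres $B(z,r)\setminus B(z,r-1)$ with $\ell\le r\le3\ell$ are disjoint, and they are connected since $d\ge2$. One of them contains no bond with $\zeta_e\ne\sigma^*_e$. After changing the sign of $\sigma^*$ if necessary, $\zeta=\sigma^*$ on that sphere. Take for $S$ the set of sites of $B(z,r-1)$ where $\zeta\ne\sigma^*$. Then $\zeta=(\sigma^*)^S$ on $B(z,r)$, and the claims follow.
\end{proof}

The bonds inside $B(z,3\ell)$ are covered by those inside at most $3^d$ boxes $B(z',\ell)$. Thus, if $D_{z'}(\sigma)\le2M+2d$ for all $z'$, then $\sigma$ has at most $\ell$ defects in each $B(z,3\ell)$. In particular Lemma~\ref{lem:repair} applies to every $\sigma\in\cG_0$.

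\begin{proof}[Proof of Theorem~\ref{thm:bottle}]
Let $F_z$ be the set of bonds inside $B(z,\ell)$. We have $|F_z|\Delta\le1/L$, and $n$ is at most a fixed power of $L$. By Lemma~\ref{lem:isol} there is $k=k(d)$ such that w.h.p.\ $|\mathcal N(F_z,\Delta)|\le2^{k-1}$ for all $z$. On this event, the set
\[
\mathcal V_z=\{|\partial S\cap F_z|:\ W(S;\sigma^*,J)\le\Delta\}
\]
has at most $2^{k-1}$ elements. Choose an integer $M_z\in[M,2M]$ at distance at least $2^{-k-1}M$ from $\mathcal V_z$, and let
\[
\cG=\{\sigma:\ D_z(\sigma)\le M_z\text{ for all }z\}.
\]

A spin flip changes each $D_z$ by at most $2d$. If $\sigma\in\partial\cG$, there is therefore a site $z$ such that the restriction of $\sigma$ to $U=B(z,3\ell)$ belongs to
\[
\cI_z=\{\zeta:\ |D_z(\zeta)-M_z|\le2d,\ \zeta\text{ has at most $\ell$ defects inside }U\}.
\]
Let $r=\lfloor2^{-k-3}M/d\rfloor$. If $\zeta$ is at distance less than $r$ from $\cI_z$, it has at most $2\ell$ defects and $|D_z(\zeta)-M_z|\le2dr$. Hence $D_z(\zeta)\notin\mathcal V_z$. The set $S$ of Lemma~\ref{lem:repair} then satisfies $W(S;\sigma^*,J)>\Delta$, so $\zeta$ is $\Delta$-improvable.

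For $\Gamma\le\Gamma_0$ we have $\Gamma|U|/\Delta\le e^{-1}$. Lemma~\ref{lem:decay} gives $\mu(\partial\cG)\le ne^{-2r}\le e^{-c\ell}$.
\end{proof}

\subsection{Large droplets in the classical model}\label{sec:droplets}

Select one endpoint $x_e$ of each bond $e$. Let $Q_e=B(x_e,3\ell)$ and let $E_e$ be the set of bonds that touch $Q_e$. Then $|E_e|\le C\ell^d$, and each bond belongs to at most $C\ell^d$ of the sets $E_e$. We define
\begin{align*}
m_e(\sigma,J)&=\min\{W(S;\sigma,J):\ \emptyset\ne S\subset Q_e\},\\
\nu_e(J)&=\min\Bigl\{\Bigl|J_e+\sum_{h\ni x_e,\,h\ne e}s_hJ_h\Bigr|:\ s_h\in\{-1,0,1\}\Bigr\},\\
b_e(J)&=\max\{|J_h|:\ h\text{ touches }B(x_e,1)\}.
\end{align*}
Lemma~\ref{lem:isol} with $k=1$ shows that
\begin{equation}\label{eq:margin}
\PP\bigl(m_e(\sigma^*,J)\le t\bigr)\le Lt .
\end{equation}
The standard Gaussian density is denoted by $\rho$.

\subsubsection{Critical droplets}

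We use the notion of critical droplet from \cite{NS}. Given $e$, let $\sigma^\pm$ minimize $\cH_J$ under the constraint $\sigma_e=\pm1$. These configurations do not depend on $J_e$. There is a threshold $\theta_e$, also a function of the other couplings, such that the ground state is $\sigma^+$ for $J_e>\theta_e$ and $\sigma^-$ for $J_e<\theta_e$. Let $J^\theta$ be obtained from $J$ by setting $J_e=\theta_e$. Both $\sigma^+$ and $\sigma^-$ are ground states for $J^\theta$. Consider the event
\[
\mathcal M_e=\{m_e(\sigma^+,J^\theta)\ge3\eta L,\ \ \nu_e(J^\theta)\ge3\varepsilon,\ \ b_e(J^\theta)\le K-2\}.
\]

\begin{lemma}\label{lem:critical}
We have $\sum_{e\in E}\EE[\rho(\theta_e)\one_{\mathcal M_e}]\ge c\,n\ell^{1-d}$.
\end{lemma}

\begin{proof}
Let $\mathcal C_e$ be the cut formed by the bonds where $\sigma^+$ and $\sigma^-$ differ. Let $\mathcal L_e$ be the event that $\mathcal C_e$ is not of the form $\partial S$ with $S\subset Q_e$. We first prove the bound with $\mathcal L_e$ in place of $\mathcal M_e$.

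Take a site $z$, at distance more than $8\ell$ from the boundary if $\Lambda$ is the cube. Let $A=B(z,4\ell)$ and let $y$ be at distance $8\ell$ from $z$. Reverse the signs of the couplings of $\partial A$ one at a time. Each intermediate environment has the law of $J$. The final one is a gauge transform of $J$, in which $\sigma^*_z\sigma^*_y$ has the opposite sign.

So $\sigma^*_z\sigma^*_y$ changes at some step. If this step reverses $J_e$, then $|\theta_e|\le|J_e|$. Moreover $\mathcal L_e$ occurs, because $z$ and $y$ are outside $Q_e$. Since $\PP(|J_e|\ge|t|)\le3\rho(t)$, we obtain
\[
3\sum_{e\in\partial A}\EE[\rho(\theta_e)\one_{\mathcal L_e}]\ge1 .
\]
There are at least $n/2$ choices of $z$, and a given bond lies in $\partial A$ for at most $C\ell^{d-1}$ of them. Summing over $z$ gives the bound for $\mathcal L_e$.

It remains to show that $\EE[\rho(\theta_e)\one_{\mathcal L_e\setminus\mathcal M_e}]\le CL^{-6}$. The event $b_e(J^\theta)>K-2$ contributes at most $Ce^{-(K-2)^2/2}\le CL^{-6}$.

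For the other two conditions, note that almost surely no nonempty cut is strictly contained in $\mathcal C_e$. Otherwise this cut, or its complement in $\mathcal C_e$, would be a nonempty cut $\partial S\subset\mathcal C_e$ that avoids $e$. Then $W(S;\sigma^+,J)=-W(S;\sigma^-,J)$. Both quantities are nonnegative by the definition of $\sigma^\pm$, so they would vanish. It follows that on $\mathcal L_e$,
\begin{equation}\label{eq:notsub}
\partial S\not\subset\mathcal C_e\qquad\text{for every nonempty }S\subset Q_e .
\end{equation}
For a bond $h\ne e$ we fix all the couplings except $J_e$ and $J_h$. We write $V(s,t)$ for the least energy of the remaining bonds given $\sigma_e=s$ and $\sigma_h=t$.

Suppose that $W(S;\sigma^+,J^\theta)<3\eta L$ for a nonempty $S\subset Q_e$. By \eqref{eq:notsub} there is $h\in\partial S$ with $\sigma^+_h=\sigma^-_h=t$, say. Then $\theta_e=(V(1,t)-V(-1,t))/2$, an expression that does not involve $J_h$. For the couplings $J^\theta$, the least excess energy of a configuration with $\sigma_h=-t$ is thus $2tJ_h$ plus a constant. It lies in $[0,6\eta L]$, which confines $J_h$ to an interval of length $3\eta L$. Summing over $h\in E_e$ and $t$ gives a probability at most $\eta L^2$.

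Suppose finally that $\nu_e(J^\theta)<3\varepsilon$. By \eqref{eq:notsub}, some bonds at $x_e$ are outside $\mathcal C_e$, whereas $e\in\mathcal C_e$. The connected set $B(x_e,1)\setminus\{x_e\}$ therefore has a bond $h\in\mathcal C_e$ inside it. If $\sigma^+_h=t$, then
\[
\theta_e=\tfrac12\bigl(V(1,t)-V(-1,-t)\bigr)-tJ_h .
\]
The other terms in $\nu_e$ do not involve $J_h$. So $J_h$ is confined to a set of measure at most $C\varepsilon$, and there are at most $C$ choices of $h$.
\end{proof}

\subsubsection{Two nearby instances}

Let $J^0_e$ and $g_e$, $e\in E$, be independent centered Gaussian variables with variances $1-\eta^2$ and $1$ respectively. Put
\[
J^1=J^0-\eta g,\qquad J^2=J^0+\eta g .
\]
Each of these has the law of $J$. We call $\sigma^1$ and $\sigma^2$ their classical ground states.

\begin{definition}
A bond $e$ is
\begin{enumerate}[i.]
\item \emph{split} if $\sigma^1_e\ne\sigma^2_e$;
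\item \emph{fragile} if, for some nonempty $S\subset Q_e$, all the bonds of $\partial S$ are split;
\item \emph{tame} if $\nu_e(J^0)\ge\varepsilon$ and $b_e(J^0)\le K$;
\item \emph{useful} if it is split, tame and not fragile.
\end{enumerate}
\end{definition}

The event $\Omega_0=\{|J^0_e|\le\ell\text{ and }|g_e|\le\ell\text{ for all }e\}$ holds w.h.p. On this event,
\begin{equation}\label{eq:close}
|W(S;\sigma,J^a)-W(S;\sigma,J^0)|\le\eta L\qquad(S\subset Q_e,\ a=1,2).
\end{equation}

\begin{proposition}\label{prop:useful}
With high probability, the number $T$ of useful bonds is at least $n\eta/L$.
\end{proposition}

\begin{proof}
The droplets may be huge, so the bonds are far from independent. We detect the useful bonds through a statistic that involves one ground state at a time. Let $\chi(t)=\min(1,(t-1)_+)$ and
\begin{gather*}
v_e=\chi\bigl(\nu_e(J^0)/\varepsilon\bigr)\,\chi\bigl(K+1-b_e(J^0)\bigr),\qquad
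w_e(\sigma)=v_e\,\chi\Bigl(\frac{m_e(\sigma,J^0)}{\eta L}\Bigr),\\
R_a=\sum_{e\in E}g_e\,\sigma^a_e\,w_e(\sigma^a),\qquad a=1,2 .
\end{gather*}
The symmetry $g\mapsto-g$ shows that $-R_1$ has the law of $R_2$.

\emph{Step 1: the mean.} Let $\sigma^\pm$, $\theta_e$ and $\mathcal M_e$ refer to $J^2$. Integrating over $g_e$ alone gives
\[
\EE[g_e\sigma^2_ew_e(\sigma^2)]=\EE\Bigl[\rho\Bigl(\frac{\theta_e-J^0_e}{\eta}\Bigr)\bigl(w_e(\sigma^+)+w_e(\sigma^-)\bigr)\Bigr].
\]
Suppose that $\mathcal M_e$ occurs, that $|J^0_e-\theta_e|\le\eta$, and that $|g_h|\le\ell$ for all $h\in E_e\setminus\{e\}$. Then $J^0$ is within $\eta\ell$ of $J^\theta$ on each bond of $E_e$, so $w_e(\sigma^+)=1$.

The variable $J^0_e$ is independent of the variables attached to the other bonds. When $|\theta_e|\le K$, its density on $[\theta_e-\eta,\theta_e+\eta]$ is at least $c\rho(\theta_e)$. The condition on $g$ fails with probability at most $C\ell^de^{-\ell^2/2}$. Lemma~\ref{lem:critical} now yields
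\[
\EE R_2\ge c\,n\eta\,\ell^{1-d}.
\]

\emph{Step 2: concentration.} Condition on $\sigma^2=\pm\sigma$. The vector $(J^0/\sqrt{1-\eta^2},g)$ is then a standard Gaussian vector conditioned on a convex cone, and $R_2$ is a locally Lipschitz function of it. Apply gauge transformations to $J^0$ and $g$ simultaneously. They leave $R_2$ unchanged, so its conditional law does not depend on $\sigma$. With $\sigma$ fixed we have
\[
|\partial R_2/\partial g_e|\le1,\qquad|\partial R_2/\partial J^0_h|\le\eta^{-1}\sum_{e:\,h\in E_e}|g_e| .
\]
The Brascamp--Lieb inequality, averaged over $\sigma$, gives $\Var R_2\le nL^2\eta^{-2}$. Since $n\ge\eta^{-5}$, this is $o((\EE R_2)^2)$. Hence w.h.p.
\begin{equation}\label{eq:R}
R_2-R_1\ge c\,n\eta\,\ell^{1-d}.
\end{equation}

\emph{Step 3: the bonds that contribute.} We work on $\Omega_0$ and look at the term of index $e$ in $R_2-R_1$. It vanishes if $E_e$ contains no split bond.

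It also vanishes if $e$ is fragile. Indeed, for the corresponding set $S$, the two numbers $W(S;\sigma^a,J^0)$ are opposite, and each is at least $-\eta L$ by \eqref{eq:close}. Both are therefore at most $\eta L$, and $w_e(\sigma^1)=w_e(\sigma^2)=0$. We also get $m_e(\sigma^1,J^1)\le2\eta L$. By \eqref{eq:margin} and Markov's inequality,
\begin{equation}\label{eq:fragile}
\text{w.h.p.\ there are at most $n\eta L^3$ fragile bonds.}
\end{equation}

If $m_e(\sigma^a,J^a)\ge3\eta L$ for $a=1,2$, the term equals $g_ev_e(\sigma^2_e-\sigma^1_e)$. It is then nonzero only if $e$ is useful.

Let $X$ be the number of remaining bonds. These are the non-fragile $e$ such that $E_e$ contains a split bond and $\min_am_e(\sigma^a,J^a)<3\eta L$. We have shown that
\[
R_2-R_1\le2\ell(T+X).
\]

We bound $X$ in terms of the number $Y$ of split bonds. If $e$ is counted in $X$, then $W(S;\sigma^a,J^a)<3\eta L$ for some $a$ and some nonempty $S\subset Q_e$, and $\partial S$ contains an unsplit bond $h$. Condition on $\sigma^1$, $\sigma^2$, $g$ and all the couplings $J^0$ except $J^0_h$. By monotonicity, $t=\sigma^1_hJ^0_h$ is a Gaussian variable conditioned on a half-line $[t_0,\infty)$.

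On this half-line, $W(S;\sigma^a,J^a)$ is nonnegative and equals $t$ plus a constant. So $t<t_0+3\eta L$. The conditional probability that this holds together with $|t|\le\ell$ is at most $C\ell\eta L$. Given $\sigma^1$ and $\sigma^2$, there are at most $C\ell^dY$ choices of $e$, and $C\ell^d$ choices of $h$ for each. Thus
\[
\EE[X\one_{\Omega_0}\mid\sigma^1,\sigma^2]\le\eta L^3Y ,
\]
and $X\le\eta L^4Y$ w.h.p. Together with \eqref{eq:R}, this shows that w.h.p.
\[
T+\eta L^4Y\ge2n\eta/L .
\]

\emph{Step 4: conclusion.} If $Y\le nL^{-5}$, the last inequality gives the claim. For the other case, note that a given bond fails to be tame with probability at most $CL^{-6}$. So w.h.p.\ at most $nL^{-5}/4$ bonds are not tame. If $Y>nL^{-5}$, it follows from \eqref{eq:fragile} that $T\ge nL^{-5}/2\ge n\eta/L$.
\end{proof}

\subsubsection{Probes}

Let $e$ be split and not fragile, and write $x=x_e$. The connected component of $x$ in the graph of unsplit bonds is not contained in $Q_e$. So there are unsplit bonds $f=\{x,x'\}$ and $f'=\{x',x''\}$ with $x''\ne x$. We choose them by a fixed rule that depends only on $\sigma^1$ and $\sigma^2$. Set
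\begin{gather*}
t_e=\sigma^1_fJ^0_f,\qquad t'_e=\sigma^1_{f'}J^0_{f'},\\
\lambda_y(\sigma,J)=W(\{y\};\sigma,J),\qquad
\varphi_e(\sigma,J)=\lambda_x(\sigma,J)^{-2}+\lambda_{x'}(\sigma,J)^{-2}.
\end{gather*}
Let $\bar t_e$ be $t_e$ rounded down to a multiple of $2\delta$. Let $\bar J^a$ be obtained from $J^a$ by replacing $t_e$ with $\bar t_e$, with $g$ unchanged.

\begin{definition}
A split, non-fragile bond $e$ is a \emph{probe} if $0\le\bar t_e\le\ell$ and the following hold, for $a=1,2$:
\begin{enumerate}[(P1)]
\item $m_e(\sigma^a,\bar J^a)\ge\Delta$;
\item $\sigma^a_f\bar J^a_f\ge1+\sum_{h\ni x,\,h\ne f}|J^a_h|$ and $\lambda_{x'}(\sigma^a,\bar J^a)\ge1$;
\item $|\varphi_e(\sigma^1,\bar J^1)-\varphi_e(\sigma^2,\bar J^2)|\ge\gamma$.
\end{enumerate}
\end{definition}

By (P2), the bond $f$ is super-satisfied in the sense of \cite{ADNS}: every ground state has $\sigma_f=\sigma^a_f$, whatever the distant couplings are.

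Using a greedy coloring, we partition $E$ into at most $L$ deterministic \emph{classes}, in each of which the sets $E_e$ are pairwise disjoint. Given $\sigma^1$ and $\sigma^2$, whether $e$ is a probe depends only on the variables attached to $E_e$.

\begin{proposition}\label{prop:probes}
With high probability, some class contains at least $G_0=n\eta L^{-\kappa-4}$ probes.
\end{proposition}

\begin{proof}
We use a pattern argument in the spirit of \cite{Ke}. Assume that $\Omega_0$ holds and that $e$ is useful. We turn $e$ into a probe by modifying $J^0$ in two steps.

First add $\Delta$ to $\sigma^1_hJ^0_h$ for every unsplit $h\in E_e\setminus\{f,f'\}$. We then choose new values for $t_e$ and $t'_e$. For $y\in\{x,x'\}$, let $p_y$ and $u_y$ be the sums of $\sigma^1_hJ^0_h$ over the unsplit and the split bonds at $y$, respectively. Then
\[
\varphi_e(\sigma^1,J^0)-\varphi_e(\sigma^2,J^0)=\Phi(p_x,u_x)+\Phi(p_{x'},u_{x'}),
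\]
where
\[
\Phi(p,u)=\frac1{(p+u)^2}-\frac1{(p-u)^2}.
\]
Since $e$ is tame, $|u_y|\le2dK$ and $|u_x|\ge\varepsilon$. For $p\ge P:=20dK$ and $|u|\le2dK$ we have
\[
4|u|/p^3\le|\Phi(p,u)|\le5|u|/p^3 .
\]
In particular $|\Phi(6P,u)|\le|\Phi(3P,u)|/4$.

Choose $t_e$ so that $p_x=P$. Choose $t'_e$ so that $p_{x'}=3P$ if $|\Phi(3P,u_{x'})|\ge2|\Phi(P,u_x)|$, and so that $p_{x'}=6P$ otherwise. In both cases
\[
|\Phi(p_x,u_x)+\Phi(p_{x'},u_{x'})|\ge2\varepsilon/P^3\ge10\gamma .
\]
The chosen values lie in $[16dK,6P]$. Let $\mathcal S$ be the square of side $\gamma$ with this point as its lower left corner. It is determined by $\sigma^1$, $\sigma^2$ and the couplings other than $J^0_f,J^0_{f'}$. In the second step we place $(t_e,t'_e)$ anywhere in $\mathcal S$.

These two steps only increase $\sigma^1_hJ^0_h$ on unsplit bonds. By monotonicity they preserve $\sigma^1$ and $\sigma^2$. They do not change the status of the other bonds of the class of $e$.

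We check that $e$ has become a probe. Every nonempty $S\subset Q_e$ had $W(S;\sigma^a,J^a)\ge0$, and $\partial S$ contains an unsplit bond. That bond has gained at least $\Delta$, even after rounding. This gives (P1). Condition (P2) and the bound on $\bar t_e$ follow from the chosen values. Finally, moving inside $\mathcal S$, rounding $t_e$ and replacing $J^0$ with $J^a$ change each $\lambda_y$ by at most $3\gamma$. These local fields exceed $10$, so (P3) holds.

We now compare probabilities. On $\Omega_0$, the first step is a translation that reduces the Gaussian density by a factor at most $\exp(C\Delta\ell|E_e|)\le2$. The square $\mathcal S$ is contained in $[0,7P]^2$, so its Gaussian measure is at least $\gamma^2e^{-50P^2}\ge L^{-\kappa}$.

Fix a class, and let $T'$ and $G$ be its numbers of useful bonds and of probes. For each fixed $g$ and each value of $(\sigma^1,\sigma^2)$, apply the construction to the set of couplings on the left-hand side below, after projecting out $(t_e,t'_e)$. Summing over these values and integrating over $g$, we get, for every $e$ in the class,
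\[
\PP(\Omega_0,\ e\text{ is useful},\ G<G_0)\le2L^\kappa\,\PP(e\text{ is a probe},\ G<G_0+1).
\]
Summing over $e$ gives
\[
\frac{n\eta}{L^2}\,\PP\Bigl(\Omega_0,\ T'\ge\frac{n\eta}{L^2},\ G<G_0\Bigr)\le2L^\kappa(G_0+1).
\]
As $G_0\ge1$, this probability is at most $4L^{-2}$. By Proposition~\ref{prop:useful}, w.h.p.\ one of the at most $L$ classes has $T'\ge n\eta/L^2$. A union bound over the classes concludes the proof.
\end{proof}

\subsection{The escape}\label{sec:escape}

In this section $\Gamma=\Gamma_0$. We denote by $\mathcal A$ the set of couplings $J$ such that $\mu_{J,\Gamma_0}(\cG_0)\ge1-1/n$. We first compute the quantum fluctuations of a strong bond.

\begin{lemma}\label{lem:response}
Let $J\in\mathcal A$, let $x=x_e$ and let $f=\{x,x'\}$ be a bond. Write $\lambda_y=\lambda_y(\sigma^*,J)$ and assume that
\[
m_e(\sigma^*,J)\ge\Delta,\qquad\sigma^*_fJ_f\ge1+\sum_{h\ni x,\,h\ne f}|J_h|,\qquad\lambda_{x'}\ge1 .
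\]
Then
\[
\sigma^*_f\,\mu(\sigma_f)=1-\frac{\Gamma^2}2\bigl(\lambda_x^{-2}+\lambda_{x'}^{-2}+O(L^{-8})\bigr),
\]
where the implied constant depends only on $d$.
\end{lemma}

\begin{proof}
Let $U$ consist of $x$, $x'$ and their neighbors. Let $\xi=\sigma^*|_U$ and $\alpha^2=\mu(\sigma|_U\ne\pm\xi)$.

Suppose that $\sigma\in\cG_0$ and $\sigma|_U\ne\pm\xi$. Then $D_x(\sigma)\ge1$, so Lemma~\ref{lem:repair} provides a nonempty $S\subset Q_e$. As $m_e(\sigma^*,J)\ge\Delta$, the restriction of $\sigma$ to $Q_e$ is $\Delta$-improvable. Lemma~\ref{lem:decay} with $r=1$ gives
\[
\alpha^2\le1/n+(\Gamma|Q_e|/\Delta)^2\le L^{-16}.
\]

We now use the decomposition \eqref{eq:local} on $U$. Every $\zeta$ with $\zeta_f\ne\sigma^*_f$ is $1$-improvable, by flipping $x$. Unless $\zeta$ is one of the four configurations $\pm\xi^x,\pm\xi^{x'}$, none of the $\zeta^y$ equals $\pm\xi$. In that case \eqref{eq:sub} gives $\|\psi_\zeta\|\le C\Gamma\alpha$.

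For $y\in\{x,x'\}$, equations \eqref{eq:local} and \eqref{eq:shift} give
\[
(H_\xi-\cE)\psi_\xi=O(\Gamma\alpha),\qquad
(H_\xi-\cE+2\lambda_y)\psi_{\xi^y}=\Gamma\psi_\xi+O(\Gamma\alpha),
\]
with errors measured in norm. Hence
\[
(H_\xi-\cE+2\lambda_y)\Bigl(\psi_{\xi^y}-\frac{\Gamma}{2\lambda_y}\psi_\xi\Bigr)=O(\Gamma\alpha).
\]
The operator on the left is at least $2$, because $\lambda_y\ge1$. Also $\|\psi_\xi\|^2=(1-\alpha^2)/2$, because $\psi$ is even. Therefore
\[
\|\psi_{\xi^y}\|^2=\|\psi_{-\xi^y}\|^2=\frac{\Gamma^2}{8\lambda_y^2}+O(\Gamma^2\alpha).
\]
Summing over $\zeta$, we find $\mu(\sigma_f\ne\sigma^*_f)=\frac{\Gamma^2}4(\lambda_x^{-2}+\lambda_{x'}^{-2})+O(\Gamma^2\alpha)$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:escape}]
The variables $J^1_e$ and $J^2_e$ have correlation $1-2\eta^2>0$. So $J^1$ and $J^2$ can be realized as conditionally independent and identically distributed, given a third Gaussian vector. By Jensen's inequality,
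\[
\PP(J\in\mathcal A)^2\le\PP(J^1\in\mathcal A,\ J^2\in\mathcal A).
\]

Let $Z=\cE(J^1,\Gamma)-\cE(J^2,\Gamma)$. Given $J^0$, this is an odd function of $g$. By \eqref{eq:var}, its gradient in $g$ has norm at most $2\eta\sqrt{dn}$. The Gaussian Poincar\'e inequality gives $\EE Z^2\le4d\eta^2n$, so w.h.p.\ $|Z|\le\eta\sqrt nL$. Put
\[
\mathcal B=\{J^1\in\mathcal A,\ J^2\in\mathcal A,\ |Z|\le\eta\sqrt nL\}.
\]
In view of Proposition~\ref{prop:probes}, it suffices to show the following for each class, where $G$ is its number of probes:
\begin{equation}\label{eq:goal}
\PP(\mathcal B,\ G\ge G_0)\le CL^{-5}.
\end{equation}

\emph{Independent bits.} Condition on $g$, $\sigma^1$, $\sigma^2$ and the set of probes of the class. Condition also on all the couplings $J^0$ except the variables $t_e$ of these probes, and on the values of $\bar t_e$ and of $t_e$ modulo $\delta$. Each $t_e$ is left with two possible values in $[\bar t_e,\bar t_e+2\delta)$, at distance $\delta$ from each other.

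All $2^G$ choices are compatible with the conditioning. Indeed, for each choice, (P2) forces every ground state of $J^a$ to agree with $\sigma^a$ on all the bonds $f$ of the probes. Among such configurations the $t_e$ only add a constant to the energy, so $\sigma^a$ remains the ground state. The set of probes is unchanged as well.

The $G$ choices are thus conditionally independent. Since $0\le\bar t_e\le\ell$, each value has probability in $[1/3,2/3]$. We encode them by $\omega\in\{0,1\}^G$. We let $\omega_e=1$ stand for the larger value of $t_e$ if $\varphi_e(\sigma^1,\bar J^1)>\varphi_e(\sigma^2,\bar J^2)$, and for the smaller value otherwise.

\emph{Monotonicity of $Z$ on $\mathcal B$.} Let $\omega\le\omega'$ be two choices for which $\mathcal B$ occurs. Apply \eqref{eq:var} to $J^1$ at $\omega'$, and to $J^2$ at $\omega$. This gives
\[
Z(\omega')-Z(\omega)\ge\sum_e\bigl(t_e(\omega')-t_e(\omega)\bigr)\,\sigma^1_f\,\bigl[\mu_{J^2(\omega)}(\sigma_f)-\mu_{J^1(\omega')}(\sigma_f)\bigr],
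\]
where $e$ runs over the probes and $f$ is the bond associated with $e$.

Conditions (P1) and (P2) persist when $\bar t_e$ is increased to $t_e$, and $\varphi_e$ changes by at most $8\delta$. Lemma~\ref{lem:response} therefore applies to both measures. Recalling that $\sigma^1_f=\sigma^2_f$, we obtain
\[
\sigma^1_f\,\bigl[\mu_{J^2(\omega)}(\sigma_f)-\mu_{J^1(\omega')}(\sigma_f)\bigr]
=\frac{\Gamma^2}2\bigl(\varphi_e(\sigma^1,\bar J^1)-\varphi_e(\sigma^2,\bar J^2)+O(L^{-8})\bigr).
\]
By (P3), the choice of the encoding, and $\gamma=L^{-7}$,
\[
Z(\omega')-Z(\omega)\ge\tfrac14\Gamma^2\delta\gamma\,\|\omega'-\omega\|_1 .
\]
The left-hand side is at most $2\eta\sqrt nL$. Hence $\|\omega'-\omega\|_1\le r_0:=8\eta\sqrt nL^{38}$.

\emph{Conclusion.} We have shown that the set of $\omega$ for which $\mathcal B$ occurs contains no chain with more than $r_0+1$ elements. Each bit can be sampled by using a fair coin with probability $2/3$, and another coin otherwise. At least $G/2$ fair coins are used, except with probability at most $C/G$. Condition on which coins are fair and on the outcomes of the others, and apply Erd\H os's theorem. For $G\ge G_0$, the conditional probability of $\mathcal B$ is then at most
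\[
\frac{C(r_0+1)}{\sqrt{G_0}}\le C\sqrt\eta\;L^{40+\kappa/2}=CL^{-5}.
\]
This proves \eqref{eq:goal}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:final}

Assume that the conclusions of Theorems~\ref{thm:bottle} and~\ref{thm:escape} hold, and let $p(\Gamma)=\mu_{J,\Gamma}(\cG)$. This is a smooth function on $(0,\Gamma_0]$. At $\Gamma=0$ the lowest even eigenvalue is simple, with an eigenvector supported on $\pm\sigma^*$. So $p(\Gamma)\to1$ as $\Gamma\to0$. On the other hand $p(\Gamma_0)<1-1/n$, because $\cG\subset\cG_0$.

The function $\phi=(\one_\cG-p)\psi$ is even, orthogonal to $\psi$, and has squared norm $p(1-p)$. The eigenvalue equation for $\psi$ gives
\[
((H-\cE)\phi)(\sigma)=\Gamma\sum_{x\in\Lambda}\psi(\sigma^x)\bigl(\one_\cG(\sigma)-\one_\cG(\sigma^x)\bigr).
\]
A term of this sum is nonzero only if $\sigma^x\in\partial\cG$. For all $\Gamma\in(0,\Gamma_0]$ we thus have
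\[
\|(H-\cE)\phi\|\le\Gamma n\sqrt{\mu(\partial\cG)}\le\beta:=ne^{-c\ell/2}.
\]

By continuity there is $\Gamma\in(0,\Gamma_0)$ with $p(\Gamma)=1-1/n$. At this field,
\[
\gap(J,\Gamma)\le\frac{\|(H-\cE)\phi\|}{\|\phi\|}\le\beta\sqrt{2n}.
\]

Furthermore, $\partial_\Gamma\psi$ is orthogonal to $\psi$, so that
\[
|p'(\Gamma)|=2\,|\langle\phi,\partial_\Gamma\psi\rangle|\le2\beta\,\bigl\|(H-\cE)^{-1}\partial_\Gamma\psi\bigr\| .
\]
Integrating over $(0,\Gamma_0)$ gives $\mathcal T(J,\Gamma_0)\ge1/(2n\beta)$.

Since $\ell=\lfloor N^{a_0}\rfloor$ and $\Gamma_0\le N^{-a_0}$, both statements of the theorem hold with $c=a_0/2$. \qed

\begin{thebibliography}{99}

\bibitem{AW} J.~Adame and S.~Warzel. Exponential vanishing of the ground-state gap of the QREM via adiabatic quantum computing. arXiv:1412.8342.

\bibitem{AKR} B.~Altshuler, H.~Krovi and J.~Roland. Anderson localization makes adiabatic quantum optimization fail. \emph{Proc. Natl. Acad. Sci. USA} 107 (2010), 12446--12450.

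\bibitem{AC} M.~H.~S.~Amin and V.~Choi. First-order quantum phase transition in adiabatic quantum computation. \emph{Phys. Rev. A} 80 (2009), 062326.

\bibitem{ADNS} L.-P.~Arguin, M.~Damron, C.~M.~Newman and D.~L.~Stein. Uniqueness of ground states for short-range spin glasses in the half-plane. \emph{Comm. Math. Phys.} 300 (2010), 641--657.

\bibitem{Ba} F.~Barahona. On the computational complexity of Ising spin glass models. \emph{J. Phys. A} 15 (1982), 3241--3253.

\bibitem{BGMP} M.~Bernaschi, I.~Gonz\'alez-Adalid Pemart\'in, V.~Mart\'in-Mayor and G.~Parisi. The quantum transition of the two-dimensional Ising spin glass. \emph{Nature} 631 (2024), 749--754; arXiv:2310.07486.

\bibitem{BL} H.~J.~Brascamp and E.~H.~Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. \emph{J. Funct. Anal.} 22 (1976), 366--389.

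\bibitem{BAGP} L.~Brodoloni, G.~E.~Astrakharchik, S.~Giorgini and S.~Pilati. Energy gap of quantum spin glasses: a projection quantum Monte Carlo study. arXiv:2602.20108.

\bibitem{Ch} S.~Chatterjee. Spin glass phase at zero temperature in the Edwards--Anderson model. arXiv:2301.04112.

\bibitem{DMV} W.~van Dam, M.~Mosca and U.~Vazirani. How powerful is adiabatic quantum computation? \emph{Proc. 42nd IEEE FOCS} (2001), 279--287.

\bibitem{Er} P.~Erd\H os. On a lemma of Littlewood and Offord. \emph{Bull. Amer. Math. Soc.} 51 (1945), 898--902.

\bibitem{FGGGS} E.~Farhi, J.~Goldstone, D.~Gosset, S.~Gutmann and P.~Shor. Unstructured randomness, small gaps and localization. arXiv:1010.0009.

\bibitem{FGGS} E.~Farhi, J.~Goldstone, S.~Gutmann and M.~Sipser. Quantum computation by adiabatic evolution. arXiv:quant-ph/0001106.

\bibitem{KN} T.~Kadowaki and H.~Nishimori. Quantum annealing in the transverse Ising model. \emph{Phys. Rev. E} 58 (1998), 5355--5363.

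\bibitem{Ke} H.~Kesten. On the number of self-avoiding walks. \emph{J. Math. Phys.} 4 (1963), 960--969.

\bibitem{Kn} S.~Knysh. Zero-temperature quantum annealing bottlenecks in the spin-glass phase. \emph{Nat. Commun.} 7 (2016), 12370; arXiv:1506.08608.

\bibitem{KS} S.~Knysh and V.~Smelyanskiy. On the relevance of avoided crossings away from quantum critical point to the complexity of quantum adiabatic algorithm. arXiv:1005.3011.

\bibitem{LMSS} C.~R.~Laumann, R.~Moessner, A.~Scardicchio and S.~L.~Sondhi. Quantum annealing: the fastest route to quantum computation? arXiv:1411.5710.

\bibitem{MVV} K.~Mulmuley, U.~V.~Vazirani and V.~V.~Vazirani. Matching is as easy as matrix inversion. \emph{Combinatorica} 7 (1987), 105--113.

\bibitem{NS} C.~M.~Newman and D.~L.~Stein. Are there incongruent ground states in 2D Edwards--Anderson spin glasses? \emph{Comm. Math. Phys.} 224 (2001), 205--218.

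\bibitem{SMTC} G.~E.~Santoro, R.~Marto\v n\'ak, E.~Tosatti and R.~Car. Theory of quantum annealing of an Ising spin glass. \emph{Science} 295 (2002), 2427--2430.

\bibitem{YNL} C.~Yin, R.~Nandkishore and A.~Lucas. Eigenstate localization in a many-body quantum system. \emph{Phys. Rev. Lett.} 133 (2024), 137101.

\end{thebibliography}

\end{document}
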